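\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cL}{{\cal L}}
\newcommand{\Zb}{\bar Z}
\newcommand{\ep}{\varepsilon}
\title{CHAOTIC AUTOIONIZATION OF A TWO-ELECTRON ATOM CAUSED BY
RELATIVISTIC PRECESSION}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Autoionization of the classical relativistic two-electron atom with large
angular momentum $M$ is studied in three dimensions, for any nuclear charge
$Z>1$ and with the full Coulomb interaction. In a limit of high excitation it
is proved, without assuming random phases, that precession of the inner orbit
makes the atom ionize by diffusion with probability tending to one. The
diffusion coefficient is found in closed form and is proportional to
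$\alpha^4M^{-6}$. The limit law of the ionization time and the corresponding
rate are obtained. For $\alpha=0$ the same initial states outlive every power
of $M$, so relativity is the cause of this process rather than a correction
to it.
\end{abstract}

A Rydberg electron under a periodic perturbation can move chaotically and
diffuse in energy until it becomes free \cite{del,cas}. In a two-electron atom
the perturbation can be supplied by the inner electron, as Belov and Krainov
pointed out \cite{bel}. Matrasulov \cite{mat} included relativistic
kinematics. For a prescribed circular inner orbit coplanar with the outer one,
he used the dipole approximation and the Chirikov criterion to obtain the
diffusion coefficient
\be
D\approx68\,Z'^{8/3}Z^{-14/3}\,\frac{n_1^8n_2^6}{M_2^{12}}\,
[1+O(Z^2\alpha^2)],\qquad Z'=Z-1 .
\label{old}
\ee
Here $n_1,n_2$ are the principal actions and $M_2$ is the outer angular
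momentum. That the motion is a diffusion is assumed in this calculation, and we
know of no published proof of it for a two-electron atom. Quantum rates at high
angular momentum have been computed by perturbation theory \cite{poi,mar}.

More is known about the gravitational three-body problem. The secular change of
a binary in one distant encounter was found in \cite{heg}, and diffusion under
many encounters was treated by a Fokker--Planck equation in \cite{ham}.
Irregular jumps caused by relativistic precession at extreme eccentricity were
found numerically in \cite{raf}. Convergence to a diffusion has been proved for
sets of initial data whose volume tends to zero \cite{cap}, and for measures
carried by an invariant lamination \cite{gua}. For the slow-fast standard map,
a central limit theorem with uniformly distributed data was proved in
\cite{blu}.

In this paper we derive chaotic autoionization from the equations of motion,
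for ensembles having a density. We start from the two-electron Hamiltonian of
\cite{mat}, but both electrons move freely in space and all multipoles are
kept. We first show that (\ref{old}) fails at large $M_2$: the
nonrelativistic atom outlives every power of $M_2$ (statement A). We then show
that the relativistic atom does ionize, in a number of revolutions of order
$(M_2/n_1)^6$, by a mechanism absent for a circular inner orbit (statement B).
Each passage of the outer electron changes the inner eccentricity slightly,
precession makes successive changes random, and the fine-structure energy so
released frees the outer electron. The formula that replaces (\ref{old}) is
(\ref{D}).

We begin with the relativistic Kepler motion of the inner electron. Write the
total energy, in atomic units and without rest energies, as $-Z^2/2n_1^2$.
Measure actions in units of $n_1$, lengths in $n_1^2/Z$ and times in
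$n_1^3/Z^2$. The total energy is then $-1/2$, the speed of light is
$c=n_1/Z\alpha$, and the kinetic energy is
$T(P)=c^2(\sqrt{1+\gamma P^2}-1)$ with $\gamma=c^{-2}$. Let $n$ be the
principal action, ${\bf L}$ the angular momentum, $L=|{\bf L}|$ and $m=L_z$.
The Kepler Hamiltonian is \cite{born}
\be
h=c^2\Big[1+\frac{\gamma}{(n-L+\sqrt{L^2-\gamma})^2}\Big]^{-1/2}-c^2
=-\frac1{2n^2}-\frac{\gamma}{2n^3L}+\frac{3\gamma}{8n^4}+O(\gamma^2).
\label{h}
\ee
The angles $\ell,g,\Omega$ conjugate to $n,L,m$ are smooth in $\gamma$. At
$\gamma=0$ they are the mean anomaly, the argument of pericentre and the
longitude of the node. We put $y=(L,g,m,\Omega)$, $e^2=1-L^2/n^2$ and
$\cos i=m/L$. The Runge--Lenz vector ${\bf A}$ has length $ne$, and at $n=1$
\be
A_x=e(\cos g\cos\Omega-\cos i\sin g\sin\Omega),\qquad A_z=e\sin i\sin g .
\label{A}
\ee
All estimates below refer to regions where $L$ is bounded away from zero.
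Constants $C$ may depend on the region and on $Z$.

Now add the outer electron. With $\ep=1/Z$, $\Zb=1-\ep$ and $r=|{\bf r}_2|$,
\be
H=h+H_2+\ep V,\quad
H_2=T\Big(\sqrt{p^2+\lambda^2/r^2}\Big)-\frac{\Zb}r,\quad
V=\frac1{|{\bf r}_1-{\bf r}_2|}-\frac1r ,
\label{H}
\ee
where $p$ and $\lambda$ are the outer radial and angular momenta. Let $M$ be
the length of the total angular momentum. Take moving axes with $x$ along
${\bf r}_2$ and the total angular momentum in the half-plane $y=0$, $z>0$. The
canonical form becomes ${\bf P}_1\cdot d{\bf r}_1+p\,dr+M\,d\phi$, where the
azimuth $\phi$ of ${\bf r}_2$ about the total angular momentum is cyclic. Hence
$r,p$ and the inner variables, referred to these axes, are canonical, and
$$
\lambda^2=\big(\sqrt{M^2-L_x^2}-L_z\big)^2+L_y^2 .
$$
We keep $Z>1$ fixed and let $\eta=1/M\to0$. The quantity $w=h+1/2$ is the
binding energy of the outer electron, up to $O(r^{-2})$.

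The first step is to remove the fast angle $\ell$. Put $u=M^2/r$ and $v=Mp$.
These variables are bounded, and $\{u,v\}=-\eta u^2$. Assume $\gamma M^3\le1$.
Say that a function is of class $j$ if it equals $\eta^ju^2F$, with $F$ smooth
in the inner variables and in $u,v,\eta,\gamma M^3$, zero values included. The
multipole expansion shows that $V$ is of class 4.

If the part of $H$ oscillating in $\ell$ is of class $j$, equate it to
$\partial_nh\,\partial_\ell\chi$ and apply the time-one flow of $\chi$, which
is also of class $j$. The new terms are of class at least $j+3$, for three
reasons: $\partial_Lh=O(\gamma)$; $H_2$ is $\eta^2$ times a smooth function and
its inner derivatives are $O(\eta^3)$; and classes add under Poisson brackets.
After finitely many steps we have, for any chosen $N$,
\be
H=h+H_2+\eta^4u^2W+R,\qquad W=-\sigma nA_x+\eta^2\ep uQ+O(\eta^3),
\label{nf}
\ee
where $\sigma=3\ep/2$, $W$ is independent of $\ell$, and $R$ is of class $N$.
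The two displayed terms of $W$ are the orbit averages of the dipole and the
quadrupole. At $n=1$,
$$
Q=\tfrac14(1-6e^2-3L_x^2+15A_x^2).
$$
Only the periodic flow generated by $n$ was used, so (\ref{nf}) holds for
circular and coplanar orbits too. The change of variables is $O(r^{-2})$ in the
inner variables. We call the system with $R$ omitted the truncated system. It
conserves $n$.

Next we calculate the effect of one revolution in the truncated system at
$\gamma=0$. With $G^2=\lambda^2-2\sigma nA_x$,
\be
M^2(H-h)=\tfrac12v^2-\Zb u+\tfrac12\eta^2G^2u^2+\eta^4\ep u^3Q+O(\eta^5u^2).
\label{binet}
\ee
In the time $d\varphi=\eta^3u^2dt$ the equations of motion are smooth, even at
$u=0$. At $\eta=0$ the point $(u,v)$ describes a circle about $(\Zb,0)$, while
the inner orbit turns once about the $z$ axis. So for
$0\le M^2w\le\Zb^2/4$ the map $\Sigma$ of the inner orbit from one apocentre to
the next is symplectic, is smooth in $\eta,M^2w,n$, and is the identity at
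$\eta=0$.

Such a map agrees, to any order in $\eta$, with the time-one flow of a
Hamiltonian $\cK$ (compare \cite{ben}). Indeed, at each order the discrepancy
is a symplectic vector field. This field is Hamiltonian, because the set of
Kepler ellipses with given $n$ and $L>{\rm const}>0$ retracts to the sphere of
circular orbits and is simply connected.

Set $n=1$ and first keep only three terms of (\ref{binet}). Then $G$ is
conserved; it is the dipole integral of \cite{gai,nik}. The pair $(u,v)$
oscillates with period $2\pi/\eta G$ in $\varphi$, and
$dy/d\varphi=\eta G\{y,G\}$. Hence one revolution is the time-$2\pi$ flow of
$$
G=\lambda-\frac{\sigma A_r}{\lambda}-\frac{\sigma^2A_r^2}{2\lambda^3}+O(\eta^5).
$$
The subscripts $r,t,\nu$ denote the radial, transverse and normal directions of
the outer orbit, so $A_r=A_x$. The flow of $\lambda$ has period $2\pi$ and
rotates the first two directions. From $\{A_i,A_j\}=\epsilon_{ijk}L_k$,
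$\{L_i,A_j\}=\epsilon_{ijk}A_k$ and
$\{\hat r_i,\hat t_j\}=\hat\nu_i\hat\nu_j/\lambda$ we get
\begin{gather*}
\{A_r,\lambda\}=A_t,\qquad\{A_t,\lambda\}=-A_r,\\
\{A_r,A_t\}=L_\nu+A_\nu^2/\lambda,\qquad\{L_\nu,A_t\}=-A_r+O(\eta).
\end{gather*}
The time-one flow of $\chi=\sigma A_t/\lambda$ therefore transforms $G$ into
$$
\lambda-\frac{\sigma^2L_\nu}{2\lambda^2}
-\frac{\sigma^2(A_\nu^2-A_t^2)}{2\lambda^3}
+\frac{\sigma^3A_r}{3\lambda^3}+O(\eta^4).
$$
A further transformation of size $\eta^3$ averages this over the flow of
$\lambda$. The result is $\lambda+G_1+O(\eta^4)$ with
$$
G_1=-\frac{\sigma^2L_\nu}{2\lambda^2}-\frac{\sigma^2(3A_\nu^2-e^2)}{4\lambda^3}.
$$
At time $2\pi$ the flow of $\lambda$ drops out. Undoing the transformations, we
find that the dipole contributes to $\cK$
$$
2\pi(G_1-\{G_1,\chi\})=2\pi G_1-\pi\sigma^3\eta^3A_x+O(\eta^4).
$$
The quadrupole contributes $\eta^3\ep\int_0^{2\pi}uQ\,d\varphi$, taken along the
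motion at $\eta=0$. There $u-\Zb$ is a first harmonic and $Q$ has only even
harmonics. So this is $2\pi\ep\Zb\eta^3$ times the average of $Q$ over
rotations about $z$. That average is $-\frac{15}8A_z^2$ plus terms independent
of $g$.

Since $\lambda$ and $L_\nu=m+O(\eta)$ do not depend on $g$, the sum of the two
contributions is
\be
\cK=-\pi\sigma^2\eta^2m+\eta^3\big[S+S_0(L,m,\Omega)\big]+O(\eta^4),
\label{K}
\ee
where $S_0$ will not be needed and
\be
S=\frac a2\,e^2\sin^2i\,\cos2g-bA_x,\qquad
a=\frac{3\pi(10Z-1)}{8Z^2},\quad b=\frac{27\pi}{8Z^3}.
\label{S}
\ee
This already settles the nonrelativistic case.

\medskip
\noindent{\bf A.} {\it Let $\alpha=0$ and fix $k,q,m_0>0$. Suppose that at an
apocentre $|m|\ge m_0$ and $M^{-q}\le w\le M^{-3}$. If $M$ is large enough, the
outer electron completes at least $M^k$ revolutions, and at all these
apocentres $w$ is within $O(w^2)$ of its initial value.}
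\medskip

To see this, note that $R$ changes $n$ by $O(\eta^{N-3})$ per revolution. Take
$N$ and the order of $\cK$ large in terms of $k$ and $q$. Then during $M^k$
revolutions the transformed $w$ changes by $o(w^2)$, and $\cK$, taken with the
initial $n$ and $w$, changes by $O(\eta^3)$. This holds as long as
$L\ge m_0/2$. But $n=1+O(\eta^3)$, so by (\ref{K}) $m$ changes only by
$O(\eta)$, and $L\ge|m|$ cannot reach $m_0/2$. Finally, at an apocentre the
original and transformed $w$ differ by $O(r^{-2})=O(w^2)$. This proves A.

Statement A includes the circular coplanar configuration. With $w=M^{-3}$ that
configuration satisfies the conditions $r_1\ll r_2$, $M_2\ll n_2$ and the
overlap condition of \cite{mat}. Formula (\ref{old}) would then give ionization
within a fixed power of $M$, so it cannot hold at large $M$. This agrees with
the exponential smallness of nonsecular effects in a single distant encounter
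\cite{heg}.

We turn to the relativistic atom. From now on
\be
M\to\infty,\qquad M^{50}\le c\le M^q ,
\label{regime}
\ee
with any fixed $q\ge50$. At fixed $Z$ and $\alpha$ this is a limit of high
excitation. We measure the binding energy on the fine-structure scale by
$X=2c^2w$. At constant $n$, formula (\ref{h}) gives
\be
X=\frac1{L_*}-\frac1L+O(\gamma),
\label{X}
\ee
where $L_*>0$ is determined by the initial $X$ and $L$. The ionization limit is
thus reached when $L$ has fallen to $L_*$.

The initial ensemble is as follows. The outer electron is at apocentre, the
angles $\ell,g,\Omega$ are uniformly distributed, and $(L,m,X)$ has any fixed
probability density with compact support in $|m|<L<1$, $X>0$. For the present
we follow the motion only while $(L,m)$ lies in
$$
\Pi_\vartheta=\{L_*<L<1-\vartheta,\ |m|<L-\vartheta\},
$$
where $\vartheta>0$ is small and fixed.

We need the return map together with its derivatives. Put
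$$
\delta=(\gamma M^3)^{1/4}\le\eta^{24},\qquad v_0=\delta^{4/3}.
$$
From here on $\Sigma$ is the map found above for $n=1$, $w=0$. We claim that
the return map of the truncated system is, in suitable coordinates,
\be
y\mapsto{\cal T}\big(\Sigma y+O(\delta)\big),\qquad
{\cal T}:\ g\mapsto g+\Theta(L),
\label{map}
\ee
provided $X\ge\eta^4$ after the pericentre passage. The error is bounded in
$C^3$ with respect to $y$.

Consider the distant part of the orbit, where $u$ is small and $|v|\le v_1$
for a small constant $v_1$. The energy relation there is
\be
\kappa-\Zb u+u^2F(y,u,v)=0,\qquad \kappa=M^2[T(p)+w],
\label{en}
\ee
with $F=\frac12+O(\eta)$ smooth. If $v$ is taken as the time, the Hamiltonian
for $y$ is $r/M=M/u$. By (\ref{en}) it equals $\Zb M/\kappa-MF/(\Zb-uF)$, and
$u$ is a smooth function of $\kappa,y,v$. After dropping a function of $v$
alone we obtain
$$
\cH=\cH_0(L,v)+B(y,v),\qquad\cH_0=\Zb M/\kappa,\qquad
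|\partial_L\cH_0|\asymp\delta^4\kappa^{-2},
$$
where $B$ is bounded with all its derivatives. We divide the orbit into three
zones.

The first zone runs from $v=-\delta$ through the pericentre to $v=\delta$.
Where $u$ is bounded below, the equations differ from those defining $\Sigma$
by $O(\gamma M^3)$. On the distant arcs $\delta\le|v|\le v_1$, the term $\cH_0$
contributes $O(\int_\delta^\infty\delta^4v^{-4}dv)=O(\delta)$, and $B$ differs
from its value at $\gamma=w=0$ by $O(M\delta^4)$. The arcs $|v|\le\delta$
contribute $O(\delta)$ to $\Sigma$. The same bounds hold for $y$-derivatives,
so this zone gives $\Sigma+O(\delta)$.

In the second zone, $v_0\le|v|\le\delta$, the flow of $\cH_0$ is a shift of $g$
with bounded derivatives, and $B$ contributes $O(\delta)$.

In the third zone, $|v|\le v_0$, the precession is fast and we average over
$g$. Put $\psi=\delta^4\kappa^{-3/2}\ge1/C$ and $\Lambda=1+\gamma M^2/\kappa$.
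Since $X\ge\eta^4$, we have $\Lambda\le C\eta^{-4}$. Also $\Lambda\ge2$ implies
$\psi\ge c$. Hence
$$
\Lambda\le C\psi^{1/12},\qquad\kappa^{1/2}\Lambda^2\to0 .
$$
Say that a function has weight $j$ if it is $O(\psi^{-j})$ and each derivative
in $y$ or $v$ multiplies this bound by $O(\Lambda)$ or $O(\kappa^{-1/2})$,
respectively. Thus $B$ has weight 0. If the part of $\cH$ oscillating in $g$
has weight $j$, equate it to $\partial_L\cH_0\,\partial_g\chi$. Then
$\kappa^{-1/2}\chi$ has weight $j+1$. The flow of $\chi$ replaces the
oscillating part by $\partial_v\chi$ and by Poisson brackets with $\chi$, all of
weight $j+1$. Eight steps leave an oscillating part of weight 8, and the total
transformation is ${\rm id}+O(v_0)$ in $C^3$.

For $v\ge0$ now subtract from $g$ the phase
$\int_{v_0}^v\partial_L\cH_0\,dv$, whose first four $L$-derivatives are
$O(\psi^2)$. This removes $\cH_0$ and leaves a Hamiltonian bounded in $C^4$.
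So this half of the zone is ${\rm id}+O(v_0)$ followed by a shift of $g$.
For $v\le0$ count the phase from $-v_0$. That half is a shift of $g$ followed
by ${\rm id}+O(v_0)$.

Composing the zones, and recording $y$ just after the total shift, we obtain
(\ref{map}) with
\be
\Theta=-\int_{-\delta}^{\delta}\partial_L\cH_0\,dv
=\frac{\pi\Zb c}{L^2X^{3/2}}\,[1+o(1)].
\label{Theta}
\ee
Here we used $\int_{-\infty}^\infty(p^2/2+w)^{-2}dp=2\pi(2w)^{-3/2}$.
Differentiation under the integral shows that (\ref{Theta}) may be
differentiated twice. Both $L$ and $X$ increase with $L$, so
\be
|\Theta'|\ge c/C,\qquad|\Theta''|\le C\eta^{-4}|\Theta'| .
\label{twist}
\ee
The same integral gives the duration of the revolution,
\be
T_2=2\pi\Zb c^3X^{-3/2}[1+o(1)].
\label{period}
\ee

If instead $X\le-\eta^4$ after the passage, the electron escapes. Indeed,
(\ref{en}) gives $T(p)>|w|$ while $w<0$, so $v$ cannot vanish. As
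$dv/d\varphi=-\Zb+o(1)$, only an interval $O(\delta)$ of $\varphi$ remains
after $v=\delta$. In it $L$, and hence $X$, changes by $O(\delta)\ll\eta^4$.
So $p$ stays above a positive number and $r\to\infty$. For large $N$ this
argument and (\ref{period}) are unaffected by $R$.

In the return map $R$ cannot be dropped, since chaos amplifies small errors. By
the representation above, the truncated flow over any part of a revolution has
its first three $y$-derivatives bounded by a fixed power of $c$. The same holds
for $n$-derivatives, which solve the inhomogeneous variational equations, and
for the advance of $\ell$, which is a quadrature. Let $c^{q_0}$ be a common
bound; $q_0$ does not depend on $N$. The terms due to $R$ in the equations, and
their derivatives, are at most $\eta^N$ times a fixed power of $c$. Put
$q_1=q_0+1$. By variation of constants and $c\le M^q$, we can fix $N$ so that
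the exact and truncated return maps of $(y,n,\ell)$ differ by
\be
O(c^{-3q_1-1})\quad\mbox{in }C^2 .
\label{rem}
\ee

One more change of variables is useful. The leading term of (\ref{K}) rotates
$\Omega$. So for $j=3,\dots,6$ a generator $\eta^{j-2}\chi_j(L,m,\Omega)$
removes the $\Omega$-dependence of the $g$-average of $\cK$ at order $\eta^j$.
These transformations are ${\rm id}+O(\eta)$, preserve $L$ and commute with
${\cal T}$. Hence (\ref{map}) keeps its form, and now
$$
\cK=\cK_0(L,m)+\eta^3S_\eta+O(\eta^7),\qquad
S_\eta=S+O(\eta),\quad\langle S_\eta\rangle_g=0,
$$
with $\cK_0=-\pi\sigma^2\eta^2m+O(\eta^3)$. For a smooth function $U(L,m)$,
both $\{U,S_\eta\}$ and $\{\{U,S_\eta\},\cK_0\}$ have zero average over $g$.
The third term of the Lie series is $O(\eta^7)$. Therefore
\be
\langle U\circ\Sigma-U\rangle_g
=\tfrac12\eta^6\langle\{\{U,S\},S\}\rangle_g+O(\eta^7).
\label{lie}
\ee

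The Chirikov parameter of (\ref{map}) is of order $\eta^3|\Theta'|$ and is
large. We now prove that $g$ does become random. The method is that of
Dolgopyat's standard pairs \cite{dol}, with the folds cut out as in \cite{blu}.
Call a curve in the space of $(y,n,\ell)$ standard if it is a graph over an
interval of $g$ of length $2\pi$, carries a probability density $\rho(g)$, and
satisfies, for $k=1,2$,
\be
\Big|\frac{d^k(L,m,\Omega)}{dg^k}\Big|\le\eta^{24},\quad
\Big|\frac{d^kn}{dg^k}\Big|\le c^{-q_1},\quad
\Big|\frac{d^k\ell}{dg^k}\Big|\le c^{q_1},\quad
\Big|\frac{d\ln\rho}{dg}\Big|\le\eta^4 .
\label{std}
\ee

At the initial apocentre all our changes of variables are $C^1$-close to the
identity in $(y,X,\ell)$. In particular, the one leading to (\ref{nf}) moves
$X$ by $O(c^2r^{-2})=O(\gamma)$. Up to $o(1)$ in total variation, we may thus
prescribe the ensemble in the new variables. It then consists of uniformly
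populated circles along which only $g$ varies, and the first half-revolution
takes these to standard curves. It suffices to treat one such circle. On it
$L_*$ is a constant, and by (\ref{rem}) formula (\ref{X}) remains valid for
$O(M^6)$ revolutions.

On a standard curve, the value of $L$ after the passage is
$$
L^+=L+\eta^3f(g)+O(\eta^{24})\quad\mbox{in }C^2,\qquad
f=-\partial_gS+O(\eta),
$$
where $L,m,\Omega$ on the right are frozen at the midpoint of the curve. In
$\Pi_\vartheta$ the coefficient of $\cos2g$ in (\ref{S}) is bounded away from
zero. So $\partial_g^2S$ is a nonzero solution of
$(\partial_g^2+1)(\partial_g^2+4)F=0$, and
$|f'|+|f''|+|f'''|+|f''''|\ge1/C$. It follows that the sets $|f'|<t$ and
$|f-{\rm const}|<t$ consist of a bounded number of intervals, of total lengths
$O(t^{1/3})$ and $O(t^{1/4})$, respectively.

Put $\xi=L-L_*$. We discard two parts of the curve.

(i) The folds, $|f'|<\eta^{19}$. They have probability $O(\eta^{19/3})$.

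(ii) The threshold layer, $|\xi+\eta^3f|\le\eta^{7/2}$. It has probability
$O(\eta^{1/8})$, and it is empty unless $\xi\le C\eta^3$.

\noindent Every other point either escapes or returns according to
(\ref{map}). On the returning part $|dL^+/dg|\ge\eta^{22}/2$. By (\ref{twist}),
the stretching factor $\mu=dg^+/dg$ of the new phase satisfies
$$
|\mu|\ge\frac{|\Theta'|\eta^{22}}{C}\ge\frac{\eta^{-28}}{C},\qquad
\frac{|\mu'|}{\mu^2}\le\frac{C|\Theta'|\eta^2}{|\Theta'|^2\eta^{44}}\le C\eta^8 .
$$
The variation of $n$ along the curve and the error (\ref{rem}) add only
$O(c^{-1})$ to $\mu$ and $\mu'$. The first two $g$-derivatives of the new
$(L,m,\Omega)$, $n$ and $\ell$ are at most $C\eta^2$, $2c^{-q_1}$ and
$2c^{q_1}$. The new density is proportional to $\rho/|\mu|$. Taking $g^+$ as
the parameter therefore restores all the bounds (\ref{std}).

Cut the image into pieces of length $2\pi$ and discard the incomplete end
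pieces, which have probability $O(\eta^{28})$. What remains is a union of
standard curves, so the construction can be repeated. We stop an orbit when it
escapes, leaves $\Pi_\vartheta$ or is discarded, and assign to it the final
actions given by $\Sigma$.

On each standard curve $\rho$ is uniform up to $O(\eta^4)$, while the actions
change by $O(\eta^3)$. So (\ref{lie}) is also the conditional expectation of
the increment of $U$, given the current curve and its predecessors. In
particular
\be
|\Delta\xi|\le C_0\eta^3,\qquad{\sf E}\,\Delta\xi=O(\eta^6),\qquad
{\sf E}(\Delta\xi)^2\ge\eta^6/C .
\label{mom}
\ee

Let us check that the discarded orbits are negligible during $s_0M^6$
revolutions, for any fixed $s_0$. Folds and end pieces have total probability
$O(\eta^{1/3})$. For the threshold layer put $\tilde\xi=\xi+2C_0\eta^3$ and
$\beta=1/100$. Taylor's formula and (\ref{mom}) give
${\sf E}\,\Delta(\tilde\xi^\beta)\le\eta^6(C-\tilde\xi^{\beta-2}/C)$. Summing
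over the revolutions $j\le s_0M^6$ that precede the stop, we get
\be
{\sf E}\sum_j\eta^6\,\tilde\xi_j^{\,\beta-2}\le C .
\label{green}
\ee
The mean number of revolutions with $\xi\le C\eta^3$ is therefore
$O(\eta^{-3\beta})$. The total loss in (ii) is $O(\eta^{1/8-3\beta})$, which
tends to zero.

We can now calculate the diffusion coefficient. In each revolution $\Omega$
advances by $-\pi\sigma^2\eta^2+O(\eta^3)$. It makes a full turn in
$O(\eta^{-2})$ revolutions, during which $L$ and $m$ change by $O(\eta)$. The
sum of (\ref{lie}) over one turn is thus a Riemann sum for the average over
$\Omega$. Integration by parts in the angles turns that average into
$\eta^6\cL U$, where
\be
\cL=\frac12\sum_{I,J\in\{L,m\}}\partial_I\,D_{IJ}\,\partial_J
\label{gen}
\ee
and $D_{IJ}$ is the covariance matrix of $(\partial_gS,\partial_\Omega S)$. By
(\ref{A}),
$$
A_x=\tfrac12e(1+\cos i)\cos(g+\Omega)+\tfrac12e(1-\cos i)\cos(g-\Omega).
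$$
Hence, with $e^2=1-L^2$ and $\cos i=m/L$,
\be
\begin{gathered}
D_{LL}=\tfrac12a^2e^4\sin^4i+\tfrac14b^2e^2(1+\cos^2i),\\
D_{Lm}=\tfrac12b^2e^2\cos i,\qquad
D_{mm}=\tfrac14b^2e^2(1+\cos^2i).
\end{gathered}
\label{Dij}
\ee
This matrix is positive definite for $|m|<L<1$.

Use the slow time $s=j/M^6$. We have shown that $U(L,m)-\int\cL U\,ds$ is a
martingale up to $o(1)$ until the stop. The jumps are $O(\eta^3)$ and their
conditional means are $O(\eta^6)$, so the processes are tight and their limits
are continuous. Extend $\cL$ from a neighbourhood of $\Pi_\vartheta$ to the
plane, with smooth, bounded, uniformly elliptic coefficients. After the stop,
continue each path by the corresponding diffusion. For such coefficients the
martingale problem has a unique solution \cite{str}, so the processes converge
in law to that diffusion. An elliptic diffusion crosses the boundary of a
convex polygon as soon as it reaches it. Hence the exit time and exit point
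from $\Pi_\vartheta$ converge jointly with the path.

It remains to remove $\vartheta$ and to show that the exit is through
$L=L_*$. By (\ref{Dij}), $D_{LL}$ and $D_{Lm}$ are divisible by $1-L$, while
$D_{LL}\mp D_{Lm}$ and $D_{Lm}\mp D_{mm}$ are divisible by $L\mp m$. So for
$U=-\ln[(1-L)(L^2-m^2)]\ge0$ the function $\cL U$ is bounded on the whole of
$\Pi_0$. The probability of leaving $\Pi_\vartheta$ through a side other than
$L=L_*$ before time $s_0$ is therefore at most $C(1+s_0)/|\ln\vartheta|$, with
$C$ independent of $\vartheta$. Next,
$$
\cL\exp(-kL)=\tfrac12\exp(-kL)
\big[k^2D_{LL}-k(\partial_LD_{LL}+\partial_mD_{Lm})\big].
$$
At $L=1$ the sum of the two derivatives is $-\frac12b^2(1+\cos^2i)<0$. Away
from $L=1$ we have $D_{LL}\ge b^2e^2/4>0$. For large $k$ the right side thus
has a positive lower bound on $\Pi_0$. By Dynkin's formula, the time $\zeta$ at
which the diffusion reaches $L=L_*$ has finite mean. Letting $M\to\infty$, then
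$\vartheta\to0$, and then $s_0\to\infty$, we see that the atom ionizes with
probability tending to one.

Finally we find the ionization time $\tau$, defined as the time of the last
pericentre passage. By (\ref{period}),
$$
\frac{\tau}{2\pi\Zb c^3M^6}=[1+o(1)]\sum_j\eta^6X_j^{-3/2}+o(1).
$$
Only the singularity at $X\asymp\xi=0$ needs attention. By (\ref{green}), the
terms with $\eta^3\le\xi\le t$ have mean sum $O(t^{1/2-\beta})$. On retained
orbits $\xi\ge\eta^{7/2}/2$, so the terms with $\xi<\eta^3$ have mean sum
$O(\eta^{6-21/4-3\beta})\to0$. For the limiting diffusion,
$\cL\xi^\beta\le C-\xi^{\beta-2}/C$ on all of $\Pi_0$, whence
${\sf E}\int_0^\zeta\xi^{\beta-2}ds<\infty$. We may thus cut off the
singularity at $\xi=t$, pass to the limit, and let $t\to0$. This completes the
proof of the main result.

\medskip
\noindent{\bf B.} {\it Fix $Z>1$. Let the ensemble described after (\ref{X})
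evolve under the exact Hamiltonian (\ref{H}). In the limit (\ref{regime}) the
outer electron escapes with probability tending to one. The actions $(L,m)$ at
the apocentre numbered $[sM^6]$, frozen after the last apocentre, converge in
law to the diffusion (\ref{gen}), (\ref{Dij}) absorbed at $L=L_*$. The number
of revolutions divided by $M^6$ converges in law to the absorption time
$\zeta$, and
\be
\frac{\tau}{2\pi\Zb c^3M^6}\ \longrightarrow\
\int_0^\zeta\Big(\frac1{L_*}-\frac1{L(s)}\Big)^{-3/2}ds
\label{tau}
\ee
in law. These limits hold jointly with the initial $(L,m,X)$. Both $\zeta$ and
the integral have finite mean.}
\medskip

Let us return to atomic units. The inner angular momentum is $M_1=n_1L$, the
outer one is $M_2\approx n_1M$, and $n_2=Z'n_1^2/(Z^2\alpha\sqrt X)$. In one
period $T_2=2\pi n_2^3/Z'^2$ we have $\Delta n_2=-n_2\Delta L/(2XL^2)$ to
leading order. The diffusion coefficient
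$D=\langle\Delta n_2^2\rangle/2T_2$ is therefore
\be
D=\frac{9\pi}{4096}\,\frac{Z^2\alpha^4n_1^2n_2^3}{Z'^2M_1^4M_2^6}
\Big[2Z^2(10Z-1)^2e^4\sin^4i+81e^2(1+\cos^2i)\Big].
\label{D}
\ee
It differs from (\ref{old}) in three ways. It is proportional to $\alpha^4$, so
it has no nonrelativistic part. It falls as $M_2^{-6}$ instead of $M_2^{-12}$.
And it vanishes for a circular inner orbit, which is why the model of
\cite{mat} does not contain the effect. The first term comes from the
quadrupole and from the dipole in second order. The second comes from the
dipole in third order and survives for coplanar orbits.

Let $\Phi(L,m)$ be the mean of the integral in (\ref{tau}) for given initial
actions and $L_*$. It solves $\cL\Phi=-X^{-3/2}$ with $\Phi=0$ at $L=L_*$. The
mean of the limit law gives the ionization time and rate
\be
\tau_D=\frac1\Gamma=\frac{2\pi n_2^3}{Z'^2}\Big(\frac{M_2}{n_1}\Big)^6
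X^{3/2}\,\Phi(L,m),
\label{rate}
\ee
with all quantities taken at the initial moment. For heavy ions
$b/a=9/[Z(10Z-1)]$ is small. If $b$ is neglected, $m$ is constant, and for
$|m|<L_*$ the equation for $\Phi$ is solved by
$$
\Phi=\frac4{a^2}\int_{L_*}^L\frac{dL'}{(1-L'^2)^2(1-m^2/L'^2)^2}
\int_{L'}^1\Big(\frac1{L_*}-\frac1{L''}\Big)^{-3/2}dL'' .
$$

Thus the relativistic atom ionizes in a number of revolutions of order $M^6$,
whereas by A the same initial states with $m\ne0$ outlive every power of $M$
when $\alpha=0$. These results are asymptotic. The exponent 50 in
(\ref{regime}) was chosen to keep the proof short. Resonance overlap suggests a
much wider range, but we have not proved this, and strongly relativistic inner
orbits are not covered. The convergence in (\ref{tau}) is in law, and we do not
assert convergence of the mean at finite $M$, which is sensitive to rare, very
long excursions. Lastly, the Hamiltonian (\ref{H}), like that of \cite{mat},
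omits spin, the magnetic interaction and radiation. In a real atom radiative
decay would have to be included on times as long as (\ref{rate}).

\end{document}
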